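\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\IP{\mathbb P}\def\IE{\mathbb E}\def\IZ{\mathbb Z}\def\IR{\mathbb R}
\def\IB{\mathbb B}\def\IH{\mathbb H}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\cR{\mathcal R}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\fs{\mathfrak s}\def\ve{\varepsilon}\def\wh{\widehat}
\def\cp{{\rm cap}}\def\lr{\leftrightarrow}\def\ngl{O(N^{-\infty})}

\begin{document}

\begin{center}
{\bf ORNSTEIN--ZERNIKE ASYMPTOTICS FOR THE VACANT SET\\ OF RANDOM INTERLACEMENTS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the probability that $0$ and $x$ are connected in the vacant set of random interlacements on $\IZ^d$, at an arbitrary level $u$ above the critical value $u_*$. So far only its principal exponential order was known. For $d\ge5$ we prove that it is equivalent to $\Psi(x/|x|)\,|x|^{-(d-1)/2}e^{-m(x)}$, with a polynomially small relative error, where $m$ is a strictly convex norm and $\Psi$ is positive and continuous. The range of dimensions is optimal: when $d=4$, the formula fails by a power of $|x|$ for every $u>u_*$.
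\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article is concerned with the exact asymptotic behavior of the connectivity function for the vacant set of random interlacements, in the non-percolative regime. The model is due to Sznitman \cite{S10}. It is a Poisson cloud of doubly infinite random walk trajectories in $\IZ^d$, $d\ge3$, whose intensity is proportional to a level $u>0$. The sites which the cloud does not visit form the vacant set $\cV^u$. By \cite{S10}, \cite{SS09} there is a value $u_*\in(0,\infty)$ below which $\cV^u$ percolates and above which it does not. We consider
\[
\tau(x)=\IP[0\stackrel{\cV^u}{\longleftrightarrow}x],\quad x\in\IZ^d,\ u>u_*.
\]

Sidoravicius and Sznitman \cite{SS10} proved a stretched exponential bound on $\tau$ when $u$ exceeds a second critical value $u_{**}$. Popov and Teixeira \cite{PT} obtained exponential decay for $d\ge4$ in the same range, and the equality $u_{**}=u_*$ was later shown by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST}. With the work of Pr\'evost \cite{P} and of Goswami, Rodriguez and Shulzhenko \cite{GRS1}, \cite{GRS2}, the principal order of $\log\tau$ is now known for all $u>u_*$, see Corollary 1.2 of \cite{GRS2}:
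\begin{equation}\label{known}
-\log\tau(x)\sim\frac\pi3(\sqrt u-\sqrt{u_*})^2\frac{|x|}{\log|x|}\ \mbox{ if }d=3,\qquad
-\log\tau(x)\asymp|x|\ \mbox{ if }d\ge4 .
\end{equation}
When $d\ge4$, it follows from the FKG inequality and subadditivity that
\begin{equation}\label{norm}
m(x)=-\lim_n n^{-1}\log\tau(nx)\ \mbox{ extends to a norm on $\IR^d$, and }\ \tau(x)\le e^{-m(x)} .
\end{equation}
This norm has the symmetries of the lattice. We write $\cW=\{t\in\IR^d;\ t\cdot x\le m(x)$ for all $x\}$ for the dual unit ball. The above results determine $\tau(x)$ up to a factor $e^{o(|x|)}$. Our main result identifies this factor.

\begin{theorem}\label{main} $(d\ge5,\ u>u_*)$

There is a continuous positive function $\Psi$ on the unit sphere such that, as $x\to\infty$ in $\IZ^d$,
\begin{equation}\label{OZ}
\tau(x)=\Psi\Big(\frac x{|x|}\Big)\,|x|^{-\frac{d-1}2}\,e^{-m(x)}\,\big(1+O(|x|^{-1/500})\big).
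\end{equation}
Moreover the unit ball of $m$ is strictly convex and has a $C^1$ boundary.
\end{theorem}

By (\ref{known}) no such formula holds when $d=3$. It fails for $d=4$ as well, although the decay is then exponential.

\begin{theorem}\label{four} $(d=4,\ u>u_*)$

There are $\alpha,C>0$ such that for all $t\in\partial\cW$ and $n\ge1$,
\begin{equation}\label{sum4}
\sum_{x:\,t\cdot x\ge n}\tau(x)\le C\,n^{-\alpha}e^{-n}.
\end{equation}
As a consequence $\liminf|x|^{\frac32+\alpha}e^{m(x)}\tau(x)<\infty$, as $x\to\infty$ in any non-empty open cone.
\end{theorem}

Formula (\ref{OZ}) is the Ornstein--Zernike law. It is known for Bernoulli percolation \cite{CCC}, \cite{CI}, for random cluster models \cite{CIV}, and for certain Ising models with exponentially decaying couplings \cite{AOV}. Those proofs rest on independence or exponential mixing. The correlations of $\cV^u$ decay only like $|x|^{2-d}$ at every level, and the finite energy property fails.

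Let us comment on the proofs. The sprinkling technique of \cite{SS10}, \cite{PT} alters $u$, hence $m$, and we cannot afford it. In its place we use a multiplicative decoupling inequality at a fixed level, Lemma \ref{BK}. Its error involves only the trajectories which meet two of the vacant paths realizing the events, and not the regions where these paths may lie. We show that a long cluster is one-dimensional above a logarithmic scale. The interaction between its two halves then behaves like $\sum_{i,j\ge1}(i+j)^{2-d}$. For $d=4$ this sum diverges logarithmically, which leads to Theorem \ref{four}. For $d\ge5$ it converges, and we can approximate $\tau$ at each scale by a Markov additive process. We then match the resulting Gaussian approximations across scales.

Several ideas come from elsewhere. The tilt by $t\in\partial\cW$ and the function $\fs$ below are taken from \cite{CI}. The proof of Lemma \ref{BK} combines the splitting argument of \cite{BK} with the perturbation formula for Poisson processes. Lemma \ref{defect} contains a weak analogue of the capacity bound of \cite{PS} for the Gaussian free field. Lemma \ref{poly} is in the spirit of \cite{A}, and Section 3 uses binary trees as in \cite{SS10}. The comparison of a transfer kernel with a rank one kernel follows \cite{K}, \cite{BS}, and Lemma \ref{spec} is the method of \cite{N}.

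Section 1 collects notation and proves the decoupling inequality. Section 2 describes the geometry of long clusters. Theorem \ref{four} is proved in Section 3. Section 4 constructs the Markovian approximation, and Section 5 concludes the proof of Theorem \ref{main}.

From now on $d\ge4$ and $u>u_*$ are fixed. The positive constants $c,C,C'$ depend only on $d$ and $u$, and may change at each occurrence. Numbered constants, as well as $A$, keep their value. All estimates are uniform in $t\in\partial\cW$. A quantity is called negligible, and written $\ngl$, if it is $O(N^{-p})$ for every $p$.

\section{Notation and a decoupling inequality}

We write $|\cdot|$ for the Euclidean norm. Balls $B(x,r)$, distances between sets and diameters refer to the norm $|\cdot|_\infty$. Paths are finite and nearest neighbor, and are often identified with their range. A set is vacant if it is contained in $\cV^u$, and $\cC$ is the vacant cluster of $0$.

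Let $P_x$ be the law of simple random walk and $g$ its Green function. For finite $K$, let $H_K$ be the entrance time, $e_K\le1$ the equilibrium measure and $\cp(K)$ its mass. The capacity is monotone and subadditive, $\cp(B(0,r))\le Cr^{d-2}$ for $r\ge1$, and
\begin{equation}\label{green}
g(x,y)\asymp(1+|x-y|)^{2-d},\qquad P_x[H_K<\infty]=\sum_yg(x,y)\,e_K(y).
\end{equation}
We denote by $\nu$ the intensity measure of the cloud at level $u$. The trajectories which meet $K$, followed from their entrance in $K$, have intensity $uP_{e_K}$, see \cite{S10}. Hence $K$ is vacant with probability $e^{-u\,\cp(K)}$. Considering which of two sets is visited first, we also find
\begin{equation}\label{iota}
\iota(K,K'):=\nu[w\mbox{ meets $K$ and $K'$}]\le C\,\cp(K)\,\cp(K')\,(1+d(K,K'))^{2-d}.
\end{equation}
The function $\iota$ is subadditive in each argument.

The assumption $u>u_*$ enters only through the exponential decay of $\tau$, which is Theorem 3.1 of \cite{PT} combined with Theorem 1.2 of \cite{DGRST}. After a union bound it reads
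\begin{equation}\label{exp}
\IP[\cC\not\subset B(0,r)]\le Ce^{-cr}.
\end{equation}
Decreasing functions of a Poisson process are positively correlated (the Harris--FKG inequality, see \cite{LP}, Chapter 20). In particular
\begin{equation}\label{fkg}
\tau(x+y)\ge\tau(x)\,\tau(y)\ge\tau(x)\,e^{-C(1+|y|)} .
\end{equation}
Finally, let $\omega$ be under $\IP_s$ a Poisson process on a finite set, with intensity $(1-s)\mu_0+s\mu_1$. For bounded $\Phi$, differentiating the Poisson weights gives
\begin{equation}\label{der}
\frac d{ds}\IE_s[\Phi]=\IE_s\Big[\sum_a(\mu_1-\mu_0)(a)\,\big(\Phi(\omega+\delta_a)-\Phi(\omega)\big)\Big].
\end{equation}
We apply this only to functions of finitely many sites, so that trajectories may be replaced by their traces on a finite set.

For a family $\cG$ of sets, $\langle\cG\rangle$ is the event that some member of $\cG$ is vacant.

\begin{lemma}\label{BK}
Let $\Gamma$ be a finite family of $k$-tuples $(S_1,\dots,S_k)$ of finite sets, each satisfying $\sum_{i<j}\iota(S_i,S_j)\le\Delta$. Let $\cG_i$ be the family of the $i$-th entries. Then
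\[
\IP[\mbox{for some tuple in $\Gamma$ all the $S_i$ are vacant}]\le e^{\Delta}\prod_{i=1}^k\IP[\langle\cG_i\rangle].
\]
The same holds for any Poisson cloud with intensity at most $\nu$.
\end{lemma}

\begin{proof}
Under $\IP_s$ let $\omega^i$, $1\le i\le k$, be the sum of a common cloud of intensity $s\nu$ and a private cloud of intensity $(1-s)\nu$, these $k+1$ clouds being independent. Let $\Phi$ be the indicator that, for some tuple in $\Gamma$, each $S_i$ is avoided by $\omega^i$. The left-hand side is $\IE_1[\Phi]$, and $\IE_0[\Phi]\le\prod_i\IP[\langle\cG_i\rangle]$.

If $\Phi=0$, all increments in (\ref{der}) vanish. Suppose $\Phi=1$, and fix a tuple which realizes this. Let $n(w)$ be the number of $i$ such that adding $w$ to $\omega^i$ alone makes $\Phi$ vanish. The private additions of $w$ contribute $n(w)$ to (\ref{der}). The common addition contributes at most $0$, and contributes $-1$ if $n(w)\ge1$. The total is thus at most $(n(w)-1)_+\le\binom{n(w)}2$. Since $w$ meets $S_i$ for each $i$ counted by $n(w)$, the $\nu$-integral of this quantity is at most $\Delta$. Hence $\frac d{ds}\IE_s[\Phi]\le\Delta\,\IE_s[\Phi]$.
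\end{proof}

For two decreasing events write $E_1\times E_2=\{\omega^1\in E_1,\omega^2\in E_2\}$. In this case the computation is exact:
\begin{equation}\label{cov}
\frac d{ds}\IP_s[E_1\times E_2]=\IE_s\big[1_{E_1\times E_2}\ \nu[w;\ \omega^1+\delta_w\notin E_1,\ \omega^2+\delta_w\notin E_2]\big]\ge0 .
\end{equation}

\section{The geometry of long clusters}

In this section we show that a cluster joining two distant points is essentially one-dimensional. The main statement is Proposition \ref{reg}. We fix $t\in\partial\cW$, so that $c\le|t|\le C$, and set
\begin{equation}\label{tilt}
\fs(x)=m(x)-t\cdot x\ge0,\qquad\tau_t(x)=e^{t\cdot x}\tau(x)\le e^{-\fs(x)}\le1 .
\end{equation}
Since $u$ is fixed, we may use the word {\it level} for $t\cdot z$. For an interval $I$ of length $|I|$, the slab $\Sigma(I)$ is the set of sites with level in $I$. A {\it crossing} of $I=[a,a']$ is a path in $\Sigma(I)$ from a level $\le a+|t|$ to a level $\ge a'-|t|$. Any path between such levels contains a crossing. When $I$ is empty or $|I|\le2|t|$, we agree that the only crossing is the empty set. By (\ref{tilt}), for $R\ge1$,
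\begin{equation}\label{cross}
\IP[B(z,R)\mbox{ contains a vacant crossing of }I]\le CR^{2d}e^{-|I|}.
\end{equation}

Let $\rho$ be a large integer, and $A\ge8$ a constant fixed in Lemma \ref{defect}. A set is {\it $\rho$-thin} if its intersection with each slab $\Sigma(I)$, $|I|=\rho$, has diameter at most $A\rho$ and capacity at most $\rho^{1.1}$. It is {\it $\rho$-light} if these intersections have capacity at most $2\rho^{1.1}$. Using overlapping slabs one sees that
\begin{equation}\label{cone}
|z-z'|\le C(|t\cdot(z-z')|+\rho)\quad\mbox{for $z,z'$ in a connected $\rho$-thin set.}
\end{equation}
Choose $c_1\in(0,1)$ so that the level varies by at most $\rho/2$ on any set of diameter $\lceil c_1\rho\rceil$. For a possibly empty interval $I$ with $|I|\le3\rho$, an {\it $(I,\rho)$-defect} is a set of one of the following types:
\begin{itemize}
\item[(a)] a path of diameter at least $A\rho/4$;
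\item[(b)] a set of diameter at most $\rho^2$ and capacity at least $\rho^{1.1}$, which is a union of paths of diameter at least $\log^2\rho$;
\item[(c)] the union of a crossing of $I$ and a path of diameter at least $c_1\rho$, at mutual distance at least $\rho^{3/4}$ (the distance to the empty set is infinite).
\end{itemize}

\begin{lemma}\label{defect}
If $A$ is a large enough constant and $\rho\ge C$, every $(I,\rho)$-defect contains one of capacity at most $2\rho^{1.1}$, and for $R\ge2$,
\[
\IP[B(z,R)\mbox{ contains a vacant $(I,\rho)$-defect}]\le R^Ce^{-|I|-c_2\rho}.
\]
\end{lemma}

\begin{proof}
A defect of type (b) is a union of paths of diameter exactly $\lceil\log^2\rho\rceil$. We add these one by one and stop when the capacity reaches $\rho^{1.1}$. A defect of type (a) contains a path of diameter $\lceil A\rho/4\rceil$, which has capacity less than $\rho^{1.1}$ or is of type (b). Each of the two paths in (c) has capacity less than $\rho^{1.1}$, or is of type (a) or (b). This proves the first claim.

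By (\ref{exp}), type (a) has probability at most $R^Ce^{-4\rho}$ when $A$ is large. For type (c) we may assume that the capacity is at most $2\rho^{1.1}$. The two paths then satisfy $\iota\le C\rho^{2.2-1.5}$. Lemma \ref{BK}, (\ref{cross}) and (\ref{exp}) give the bound $R^Ce^{C\rho^{0.7}-|I|-c\rho}$.

Let $S$ be of type (b) and $k=\lceil\rho^{1.05}\rceil$. Two independent points with law $e_S/\cp(S)$ give $g$ the mean value $1/\cp(S)$. Sampling $2k$ points and keeping the better half, we find $z_1,\dots,z_k\in S$ with $\sum_{j\ne i}g(z_i,z_j)\le C\rho^{-0.05}$ for each $i$. Their mutual distances are at least $\rho^c$. Each lies on a path in $S$ of diameter $\lceil\log^2\rho\rceil$, and by (\ref{iota}), Lemma \ref{BK} applies to these paths with $\Delta=k$. Summing over the $z_i$, we bound the probability of type (b) by
$CR^d(C\rho^{2d}e^{-c\log^2\rho})^k\le R^Ce^{-4\rho}$.
\end{proof}

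In the rest of the section $N\ge C$, $\IB=B(0,N^2)$, and the site $x$ and the integer $\ell$ satisfy
\[
|x|\le N^{3/2},\quad t\cdot x\ge0,\quad\log N\le\ell\le N^{3/2},\quad\mbox{and }\ell\ge\log^2N\mbox{ if }d=4 .
\]
We set $I_x=[0,t\cdot x]$. Let $\rho\ge\ell$, and let $S,S'\subset\IB$ be $\rho$-light, the levels of $S'$ exceeding those of $S$ by at least $\rho^{3/4}$. Cutting both sets into slabs we obtain
\begin{equation}\label{inter}
\iota(S,S')\le C\rho^{2.2}\sum_{0\le i,j\le CN^2}\big(\rho^{3/4}+(i+j)\rho\big)^{2-d}\le C\rho^{3/4}.
\end{equation}

\begin{lemma}\label{cut}
Let $\rho\ge\ell$, let $J$ be an interval and $\cG$ a family of $\rho$-light subsets of $\Sigma(J)\cap\IB$. Then
\[
e^{t\cdot x}\,\IP[x\in\cC\subset\IB,\ \cC\mbox{ is $\rho$-light},\ \langle\cG\rangle]\le N^Ce^{C\rho^{3/4}+|J\cap I_x|}\,\IP[\langle\cG\rangle].
\]
\end{lemma}

\begin{proof}
Remove from $I_x$ the open $\rho^{3/4}$-neighborhood of $J$. At most two intervals remain, of total length at least $t\cdot x-|J\cap I_x|-2\rho^{3/4}$, and $\cC$ contains $\rho$-light crossings of them. We conclude with Lemma \ref{BK}, (\ref{inter}) and (\ref{cross}).
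\end{proof}

Let $\cR=\cR(x,N,\ell)$ be the event that $\cC\subset B(0,N^2/2)$ and that, for all integers $\rho\ge\ell$ and intervals $J$ of length $3\rho$ with integer endpoints, $\Sigma(J)\cap\IB$ contains no vacant $(J\cap I_x,\rho)$-defect.

\begin{proposition}\label{reg}
On $\{0\lr x\}\cap\cR$, the cluster $\cC$ is $\rho$-thin for every integer $\rho\ge\ell$, and
\begin{equation}\label{near}
\begin{array}{l}
\mbox{each site of a vacant path in $\IB$ of diameter at least $\ell$ lies within}\\
\mbox{distance $C\ell$ of $\cC$, and its level lies within distance $C\ell$ of $I_x$.}
\end{array}
\end{equation}
Moreover, for all $z,z'$ with $t\cdot z\le t\cdot z'$,
\begin{align}
e^{t\cdot x}\,\IP[0\lr x,\ \cR^c]&\le N^Ce^{-c\ell},\label{Rc}\\
e^{t\cdot x}\,\IP[0\lr x,\ \cR,\ z,z'\in\cC]&\le e^{C\ell}\,\tau_t(z'-z).\label{pair}
\end{align}
\end{proposition}

\begin{proof}
Assume that $x\in\cC\subset\IB$ and that the defects in the definition of $\cR$ are absent for one given $\rho$. We show that $\cC$ is $\rho$-thin. Given $I$ of length $\rho$, choose $J\supset I$ as in the definition, with margins at least $\rho-1$. The cluster contains a crossing $\gamma$ of $J\cap I_x$, of diameter less than $A\rho/4$ by (a). If $\cC\cap\Sigma(I)$ had diameter larger than $A\rho$, one of its sites would be at distance at least $A\rho/4$ from $\gamma$. A path in $\cC$ of diameter $\lceil c_1\rho\rceil$ from this site would complete a defect of type (c). If its capacity exceeded $\rho^{1.1}$, we would get a defect of type (b) by attaching to each of its sites a path in $\cC$ of diameter $\lceil\log^2\rho\rceil$.

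A site as in (\ref{near}) lies on a vacant path of diameter $\lceil c_1\ell\rceil$ in some $\Sigma(J)\cap\IB$, $|J|=3\ell$. By (c), a crossing of $J\cap I_x$ in $\cC$ is non-empty and within distance $\ell^{3/4}$ of this path. This gives (\ref{near}).

For (\ref{Rc}) we may assume by (\ref{exp}) that $\cC\subset B(0,N^2/2)$. Let $\rho\ge\ell$ be the largest integer for which there is a defect; it exists because $\IB$ is finite. Then $\cC$ is $(\rho+1)$-thin, hence $\rho$-light. By Lemmas \ref{defect} and \ref{cut}, each pair $(\rho,J)$ contributes at most $N^Ce^{C\rho^{3/4}-c_2\rho}$. We sum over $\rho$ and over the at most $C(N^2+\rho)$ relevant intervals $J$.

For (\ref{pair}), let $a\le a'$ be the points of $I_x$ closest to $t\cdot z$ and $t\cdot z'$. By (\ref{cone}) and (\ref{near}), $\cC$ contains a crossing of $[a,a']$ whose endpoints are within $C\ell$ of $z$ and $z'$; if the crossing is empty, then $|z-z'|\le C\ell$. By (\ref{fkg}) such a crossing is vacant with probability at most $e^{C\ell}\tau(z'-z)$. We apply Lemma \ref{cut}, noting that $a'-a\le t\cdot(z'-z)$ and $N\le e^\ell$.
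\end{proof}

\section{The renormalization scheme in dimension four}

In this section $d=4$, and we prove Theorem \ref{four}. We first show that a long connection has a positive density of places where it can be cut inside a bounded ball. We then insert this information in (\ref{cov}).

For a large integer $L_0$ we define $L_{i+1}=2L_i+\lceil L_i^{3/4}\rceil$, so that $2^iL_0\le L_i\le2^{i+1}L_0$. The two children of an interval of length $L_{i+1}$ are its initial and final subintervals of length $L_i$. An interval of length $L_i$ is thus the root of a binary tree with $2^i$ leaves of length $L_0$. We fix a deterministic rule for extracting a crossing of a given interval from a path.

A {\it bundle} over $I$ is a non-empty finite family of crossings of $I$. Its diameter, capacity and vacancy are those of its union. By extraction it induces bundles over the children of $I$, and successively over all descendants. A bundle over $I$ is {\it narrow} if its diameter is at most $A|I|$ and its capacity at most $|I|^{1.1}$. A bundle which is not narrow contains an $(I,|I|)$-defect: one of type (a) or (c) if the diameter is too large, and one of type (b) otherwise. Let $b(\cB)$ be the number of leaves over which the bundle induced by $\cB$ is not narrow.

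\begin{lemma}\label{bundle}
If $L_0\ge C$, then for $i\ge1$, $|I|=L_i$ and $z\in\IZ^4$, the probability that $z$ belongs to a vacant narrow bundle $\cB$ over $I$ with $b(\cB)\ge2^{i-1}$ is at most $e^{-(1+c)L_i}$.
\end{lemma}

\begin{proof}
Let $q_i\ge1$ be the smallest number such that for all $I,z,j$ the same probability, with the condition $b(\cB)\ge j$, is at most $q_ie^{-L_i-c_2jL_0}$. By (\ref{cross}), $q_0\le L_0^C$.

A narrow bundle of generation $i+1$ containing $z$ induces two bundles in $B(z,AL_{i+1})$. They have capacity at most $L_{i+1}^{1.1}$ and mutual distance at least $cL_i^{3/4}$, so that $\iota\le CL_i^{3/4}$. Each of them is narrow or contains a defect. Hence, for $j'\le2^i$, this ball contains a vacant bundle with $b=j'$ over a given child with probability at most
\[
L_i^C\big(q_ie^{-L_i-c_2j'L_0}+e^{-L_i-c_2L_i}\big)\le2L_i^C\,q_i\,e^{-L_i-c_2j'L_0}.
\]
We apply Lemma \ref{BK} and sum over the two values of $b$. This yields $q_{i+1}\le\exp(CL_i^{3/4})\,q_i^2$, whence $\log q_i\le C2^iL_0^{3/4}$. The claim follows on taking $j=2^{i-1}$ and $L_0$ large.
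\end{proof}

We fix $L_0$ so that the lemma holds, and so that $\sum_{z'\in K\setminus\{z\}}g(z,z')\le\frac12$ for $z\in K$, whenever the levels of the finite set $K$ are $L_0^{3/4}$-separated. By (\ref{green}), $e_K\ge c$ on such a set.

\medskip\noindent
{\it Proof of Theorem \ref{four}.} Let $n$ be large, $N=n$, $\ell=\lceil\log^2n\rceil$, and
\[
U(n)=e^n\sum_{t\cdot y\ge n}\tau(y),\qquad Y_n=\{y;\ n\le t\cdot y\le n+\ell,\ \tau_t(y)\ge n^{-6}\}.
\]
By (\ref{norm}), $U(n)\le Cn^3$, $Y_n\subset B(0,Cn)$, and the sites outside $Y_n$ contribute at most $Cn^{-2}$ to $U(n)$. We claim that for some $c_3\in(0,1)$,
\begin{equation}\label{gain}
\IP[0\lr y\lr y+y']\ge n^{c_3}\,\tau(y)\,\tau(y')\quad\mbox{for all }y,y'\in Y_n .
\end{equation}

Put $x=y+y'$, $E_1=\{0\lr y$ in $\IB\}$ and $E_2=\{y\lr x$ in $\IB\}$. For each $i$ with $\sqrt n\le L_i\le n/2$, extract a crossing of $t\cdot y-[L_i,2L_i]$ from every self-avoiding path realizing $E_1$. These crossings form a bundle $\cB_i$. Let $E_1^*$ be the event that $E_1$ occurs and that either $b(\cB_i)\ge2^{i-1}$ for some such $i$, or the cluster of $y$ in $\IB$ is not $\ell$-thin. This event is decreasing. Define $E_2^*$ in the same way, with the intervals $t\cdot y+[L_i,2L_i]$.

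On $\{0\lr x\}\cap\cR$ the bundles $\cB_i$ are narrow. Thus (\ref{Rc}), Lemma \ref{bundle}, and Lemma \ref{cut} with $\rho=L_i$ show that $e^{t\cdot x}\IP[E_1^*\cap E_2]$ is negligible. By the monotonicity in (\ref{cov}), so is $e^{t\cdot x}\IP_s[E_1^*\times E_2]$, uniformly in $s$, and the same holds for $E_1\times E_2^*$. On the other hand $e^{t\cdot x}\IP_s[E_1\times E_2]\ge e^{t\cdot x}\IP[E_1]\,\IP[E_2]\ge cn^{-12}$. Hence $(E_1\setminus E_1^*)\times(E_2\setminus E_2^*)$ carries at least half of $\IP_s[E_1\times E_2]$.

On this event choose one site in each narrow leaf bundle. We obtain two sets $K_1,K_2$, each with $L_0^{3/4}$-separated levels. By (\ref{cone}), scale $i$ gives each of them at least $2^{i-1}$ sites within distance $CL_i$ of $y$. A trajectory which covers $B(z,AL_0)$ for some $z\in K_j$ destroys $E_j$. Consider the trajectories which enter $K_1$ at a site $z$, follow a prescribed loop of bounded length covering $B(z,AL_0)$, later enter $K_2$, and follow such a loop there. Their $\nu$-measure is at least
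\[
c\sum_{z\in K_1,\,z'\in K_2}e_{K_1}(z)\,g(z,z')\,e_{K_2}(z')\ge c\sum_i4^iL_i^{-2}\ge c\log n .
\]
So (\ref{cov}) gives $\frac d{ds}\log\IP_s[E_1\times E_2]\ge c\log n$, and (\ref{gain}) follows.

We now sum (\ref{gain}) over $y$ and $y'$. On $\{0\lr x\}\cap\cR$ we have $|\cC\cap Y_n|\le C\ell^4$, so that by (\ref{Rc})
\[
n^{c_3}\big(U(n)-Cn^{-2}\big)_+^2\le C\ell^4\,U(2n)+O(n^{-\infty}).
\]
If $U(n)\ge n^{-c_3/3}$ for some $n\ge C$, then $U(2n)\ge n^{c_3/2}U(n)^2\ge n^{c_3/6}U(n)$. This can be iterated, and contradicts the bound $U(n)\le Cn^3$. Thus (\ref{sum4}) holds with $\alpha=c_3/3$.

By Alexandrov's theorem, any open cone contains a point $x_0$ with $m(x_0)=1$ at which $m$ has a second order expansion. Let $t=\nabla m(x_0)$. There are at least $cn^{3/2}$ sites with $|x-nx_0|\le\sqrt n$ and $n\le t\cdot x\le n+|t|$, and $m(x)-n$ is bounded on them, uniformly in $n$. By (\ref{sum4}) one of them satisfies $e^{m(x)}\tau(x)=O(n^{-3/2-\alpha})$. \hfill$\square$

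\section{The Markovian approximation}

From now on $d\ge5$. In this section we approximate $\tau_t$ by a product of transfer kernels (Proposition \ref{markov}), and compare these with kernels of rank one (Proposition \ref{doeblin}).

We first introduce lattice hyperplanes adapted to $t$. By symmetry suppose that $t_1\ge\dots\ge t_d\ge t_{d+1}:=0$. Put $h_i(z)=z_1+\dots+z_i$, and choose $j$ with $t_j>t_{j+1}$. If $z^*$ is the decreasing rearrangement of $(|z_i|)$, then $m(z)=m(z^*)\ge t\cdot z^*$, so that
\[
\fs(z)\ge\sum_i(t_i-t_{i+1})\big(h_i(z^*)-h_i(z)\big)\ge(t_j-t_{j+1})\big(|z|_\infty-h_j(z)\big).
\]
By compactness we can therefore cover $\partial\cW$ by finitely many relatively open sets, on each of which one linear form $h\ne0$ with coefficients in $\{0,\pm1\}$ satisfies
\begin{equation}\label{H}
|z|_\infty\le2h(z)+C\fs(z)\quad\mbox{and}\quad|z|\le C\big(t\cdot z+\fs(z)\big),\quad\mbox{for all }z .
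\end{equation}
(The second inequality just says that $m$ is a norm.) We work in one of these open sets, call $h(z)$ the {\it height} of $z$, and write
\[
\IH_n=\{z\in\IZ^d;\ h(z)=n\},\qquad Z_n=\sum_{x\in\IH_n}\tau_t(x).
\]
A path cannot skip a height. By (\ref{H}), $\tau_t(x)\le e^{-c|x|}$ when $|x|_\infty\ge3h(x)$, so $Z_n\le Cn^{d-1}$ for $n\ge1$. We let $x_n$ be a point of $\IH_n$ where $\tau_t$ is maximal.

\begin{lemma}\label{poly}
For all $n\ge0$, $\tau_t(x_n)\ge(n+2)^{-C}$.
\end{lemma}

\begin{proof}
It suffices to consider large $n$. Define $a_n$ by $\max\{\tau(x);\,t\cdot x\ge n\}=e^{-n-a_n}$. Then $0\le a_n\le Cn$, the maximizers lie in $B(0,Cn)$, and $a_n=o(n)$ because $t\in\partial\cW$. Take $N=n$ and a maximizer $x$ for $2n$. On $\{0\lr x\}\cap\cR$ the cluster contains $\ell$-light crossings of $[0,n-\ell^{3/4}]$ and $[n,2n]$. Lemma \ref{BK}, (\ref{inter}), (\ref{fkg}) and (\ref{Rc}) give
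\[
e^{-a_{2n}}\le n^C\big(e^{C\ell^{3/4}-2a_n}+e^{-c\ell}\big).
\]
With $\ell=\lceil C'(a_n+\log n)\rceil$ we get $a_{2n}\ge2a_n-C(a_n^{3/4}+\log n)$. Suppose that $a_n/\log n$ exceeds a large constant for some large $n$. By induction $a_{2^in}\ge(3/2)^ia_n$. The relative errors in the recursion are then summable, and $\liminf_i2^{-i}a_{2^in}>0$, a contradiction. Thus $a_n\le C\log n$.

Now take a maximizer $x$ for $C'n$. Then $\tau_t(x)\ge n^{-C}$, and $h(x)\ge n$ by (\ref{H}) if $C'$ is large. If $\ell$ is a large multiple of $\log n$, the event $\{0\lr x\}\cap\cR$ has probability at least $\tau(x)/2$. On it $\cC$ contains a site $z\in\IH_n\cap\IB$, and $t\cdot z\ge0$ by (\ref{cone}) and (\ref{near}). The claim follows from (\ref{pair}), applied to the pairs $(0,z)$.
\end{proof}

For the remainder of the article $N$ is large and
\[
\ell=\lceil(\log N)^{6/5}\rceil,\quad r=\lfloor N^{1/10}\rfloor,\quad R=\lfloor N^{1/8}\rfloor,\quad D=\lceil N^{49/50}\rceil .
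\]
The point of this choice of $\ell$ is that $e^{-c\ell}$ is negligible, whereas $e^{C\ell^{3/4}}=N^{o(1)}$.

A set is {\it directed} if $\fs(z'-z)\le C_1\ell$ for any two of its sites with $t\cdot z\le t\cdot z'$. By (\ref{H}) such sites satisfy
\begin{equation}\label{dir}
|z'-z|_\infty\le2h(z'-z)+C\ell,\qquad|z'-z|\le C\big(t\cdot(z'-z)+\ell\big).
\end{equation}
Let $\cR'=\cR\cap\{\cC$ is directed$\}$. By (\ref{Rc}) and (\ref{pair}) we can fix $C_1$ so that $e^{t\cdot x}\IP[0\lr x,(\cR')^c]$ is negligible. On $\{0\lr x\}\cap\cR'$ the heights of $\cC$ lie in $[-C\ell,h(x)+C\ell]$, and the sites described in (\ref{near}) which have a given height form a set of diameter at most $C\ell$.

\begin{lemma}\label{uniq}
Let $x$ be as in Section 2 and $0\le s\le h(x)-r$. For $s'>s$ let $\cN(s')$ be the number of components of $\cV^u\cap\IB\cap\{s\le h\le s'\}$ which meet both $\IH_s$ and $\IH_{s'}$. Then
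\[
e^{t\cdot x}\,\IP[0\lr x,\ \cN(s+r)\ge2]\le N^{-1/20+o(1)}\,\tau_t(x)+\ngl .
\]
\end{lemma}

\begin{proof}
Put $q=\lfloor\sqrt r\rfloor$, $s_i=s+iq$ and $s_i'=s_i+\lfloor q/2\rfloor$. On the event $E=\{0\lr x,\ \cR',\ \cN(s+r)\ge2\}$, choose paths $\gamma\subset\cC$ and $\gamma'$ from $\IH_s$ to $\IH_{s+r}$ in two different components. Fix $1\le i<q$. Stop both paths on reaching height $s_i'+\ell^2$, and consider their portions after the last visit to height $s_i'$. These portions start within $C\ell$ of each other, end within $C\ell$ of each other, and gain at least $c\ell^2$ in level by (\ref{dir}). So both contain crossings of a common interval $J\subset I_x$ of length $3\ell$ with integer endpoints. As there is no defect of type (c), they are joined by a path $\sigma\subset\IB$ of at most $d\ell^{3/4}$ steps, starting at a height in $[s_i',s_i'+\ell^2]$. Let $\mathcal S_i$ be the set of all paths with these last properties.

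For fixed $\sigma\in\mathcal S_i$, let $\omega^\sigma$ be the cloud deprived of the trajectories meeting $\sigma$. It is independent of the deleted trajectories, and its law is at most $e^{C\ell^{3/4}}\IP$. If $\sigma$ is the path found above, then $x\in\cC$ and $\sigma\subset\cC$ in $\omega^\sigma$. Let $K$ be the union of the components counted by $\cN(s_i)$ in $\omega^\sigma$. Given $\omega^\sigma\in\{0\lr x\}\cap\cR'$, a deleted trajectory meets $K$ with probability at most
$\iota(\sigma,K)\le\ell^C\sum_{j\ge q/3}j^{2-d}\le\ell^C/q$.
If none does, $K$ was already vacant, so the initial parts of $\gamma$ and $\gamma'$ lie in different components of $K$. In $\omega^\sigma$ they are connected between heights $s$ and $s_{i+1}$. Every component counted by $\cN(s_{i+1})$ contains one counted by $\cN(s_i)$, so $\cN(s_{i+1})<\cN(s_i)$ in $\omega^\sigma$.

We have $|\mathcal S_i|\le N^C$, and on $\{0\lr x\}\cap\cR'$ at most $N^{o(1)}$ of these paths lie in $\cC$. Summing over $\sigma$ we find
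\[
\IP[E]\le N^{o(1)}\Big(\frac{\tau(x)}q+\IP[0\lr x,\ \cR',\ \cN(s_{i+1})<\cN(s_i)]\Big)+e^{-t\cdot x}\,\ngl .
\]
The function $\cN$ is non-increasing, and $\cN(s_1)\le\ell^C$ on $\{0\lr x\}\cap\cR'$. Averaging over $i$ proves the lemma.
\end{proof}

Let $h(y')\ge h(y)+D$. A {\it link} from $y$ to $y'$ is a connected set containing $y$ and $y'$, with heights in $[h(y)-r,h(y')+r]$, any two sites of which satisfy
\begin{equation}\label{link}
|z-z'|_\infty\le2|h(z)-h(z')|+\ell^2 .
\end{equation}
It is {\it strict} if it is moreover $\ell$-thin and directed. A site is {\it active} if a vacant path joins it to a site at distance $R$. We set
\[
\phi_y=\big|\{y\}\cup\{z\in B(y,\ell^{4d});\ z\mbox{ active},\ h(z)=h(y)\}\big|^{-1}.
\]
This weight depends only on the sites of $\Lambda_y=B(y,2R)$, and $1/M\le\phi_y\le1$ with $M=(3\ell^{4d})^d$.

The {\it state} $\eta$ is the set of sites of $\IB$ visited by the trajectories which meet $\Lambda_0$. Its law $\pi$ has finite support, and $\phi_0$ is a function $\phi(\eta)$. For $D\le h(y)\le N$ we define
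\[
T(\eta,\eta';y)=e^{t\cdot y}\,\IP\left[\begin{array}{l}\mbox{some link from $0$ to $y$ avoids $\eta$, $y+\eta'$, and}\\ \mbox{all trajectories which do not meet $\Lambda_0\cup\Lambda_y$}\end{array}\right].
\]
Given heights $0=s_0<\dots<s_k=n\le N$ with gaps at least $D$, and $x\in\IH_n$, we put
\begin{equation}\label{G}
G(x)=\sum_{(y_j)}\ \sum_{\eta_0,\dots,\eta_k}\ \prod_{j=0}^k\pi(\eta_j)\prod_{j=1}^{k-1}\phi(\eta_j)\prod_{j=1}^kT(\eta_{j-1},\eta_j;y_j-y_{j-1}),
\end{equation}
where $y_0=0$, $y_k=x$ and $y_j\in\IH_{s_j}$. Note that $k\le N^{1/50}$, and that only sites $y_j\in B(0,3N)$ contribute. We define $T^\circ$ and $G^\circ$ in the same way with strict links.

\begin{proposition}\label{markov}
There is a function $\epsilon\ge0$ on $\IH_n$ with negligible sum, such that
\begin{equation}\label{approx}
(1-N^{-1/40})\,\tau_t-\epsilon\le G^\circ\le G\le(1+N^{-1/40})\,\tau_t\quad\mbox{on }\IH_n .
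\end{equation}
If $\delta_N$ is negligible, the sequences with $\tau_t(y_j-y_i)\le\delta_N$ for some $i<j$ make a negligible contribution to $\sum_xG(x)$.
\end{proposition}

\begin{proof}
Let $f_j$ be the indicator that some link from $y_{j-1}$ to $y_j$ is vacant, and
\[
\Phi=\prod_{j=1}^kf_j\prod_{j=1}^{k-1}\phi_{y_j},\qquad F=\sum_{(y_j)}\Phi .
\]
Define $F^\circ\le F$ with strict links. Both vanish outside $\{0\lr x\}$.

\smallskip
{\it Lower bound on $F^\circ$.} The sites with $|x|>N^{3/2}$ or $t\cdot x<0$ are absorbed in $\epsilon$. For the others, assume that $\{0\lr x\}\cap\cR'$ occurs, and that each window of heights $[s_j-r,s_j]$ and $[s_j,s_j+r]$, $0<j<k$, is traversed by only one component, in the sense of Lemma \ref{uniq}. By (\ref{near}) and (\ref{dir}), the path from an active site of $\IH_{s_j}$ within $\ell^{4d}$ of $\cC$ traverses one of the two windows, so the site belongs to $\cC$. Hence $\phi_y=|\cC\cap\IH_{s_j}|^{-1}$ on $\cC\cap\IH_{s_j}$. Take a path in $\cC$ from a site of $\IH_{s_{j-1}}$ to a site of $\IH_{s_j}$. An excursion below $s_{j-1}$ which reaches height $s_{j-1}-r$ has both endpoints in the traversing component, and can be rerouted within it. The same holds above $s_j$, and there are no such excursions at $s_0$ and $s_k$. We obtain a strict link. Thus $F^\circ\ge1$, and by Lemma \ref{uniq},
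\[
e^{t\cdot x}\,\IE[F^\circ]\ge\big(1-kN^{-1/20+o(1)}\big)\tau_t(x)-\ngl .
\]

{\it Upper bound on $F$.} If $F>0$, choose a sequence $(y_j)$ with vacant links, and let $S$ be the union of these links. Call $j\in\{1,\dots,k-1\}$ exceptional if $\IH_{s_j}\cap B(0,3N)$ contains an active site $z_j$ at distance larger than $\ell^{4d}/2$ from $y_j$. For any other $j$, the sum of $\phi_y$ over the active sites of this set is at most $1$. So $F\le(7N)^{di}$ if there are $i$ exceptional indices. By (\ref{link}), $S$ has at most $C\ell^{2d}$ sites of each height, and $|z_j-z|\ge c(\ell^{4d}+|h(z)-s_j|)$ for $z\in S$. Lemma \ref{BK} therefore applies with $\Delta=i$ to $S$ and to vacant paths of diameter $\ell$ from the $z_j$. The probability of having $i$ exceptional indices is thus at most $(N^Ce^{-c\ell})^i\,\tau(x)$, and
\begin{equation}\label{Fplus}
\IE[(F-1)_+]\le\ngl\,\tau(x).
\end{equation}

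{\it Decoupling.} Fix $(y_j)$. We show that the corresponding term of (\ref{G}) and $e^{t\cdot x}\IE[\Phi]$ agree up to a factor $\exp(\pm N^{-1/10})$. The argument also applies to strict links, and so completes the proof of (\ref{approx}).

Evaluate each factor of $\Phi$ on its own cloud. We use (\ref{der}) with points $(w,V)$, where $V$ is the set of factors whose cloud receives $w$. Under $\mu_1$, $w$ has intensity $\nu$ and $V$ consists of all factors. Under $\mu_0$, each of the following points has intensity $\nu(dw)$: the point with $V=\{f_j,\phi_{y_j},f_{j+1}\}$, undefined factors omitted, for each $0\le j\le k$ such that $w$ meets $\Lambda_{y_j}$; and the point with $V=\{f_j\}$, for each $j$ such that $w$ avoids $\Lambda_{y_{j-1}}\cup\Lambda_{y_j}$. Then $\IE_1[\Phi]=\IE[\Phi]$, and $e^{t\cdot x}\IE_0[\Phi]$ is the term of (\ref{G}).

All increments vanish when $\Phi=0$. Otherwise fix links $S_j$ realizing the $f_j$, and let $\delta(w)\Phi$ be the net contribution of $w$ to (\ref{der}). Let $b$ be the number of boxes $\Lambda_{y_j}$ met by $w$.

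If $b=0$, then as in Lemma \ref{BK}, $|\delta(w)|$ is at most the number of pairs of links met by $w$. Outside the boxes, $S_j$ has heights in $[s_{j-1}+R/2,s_j-R/2]$. These $w$ therefore contribute to $\int|\delta|\,d\nu$ at most
\[
k\,\ell^C\sum_{i,i'\ge R/2}(i+i')^{2-d}\le k\,\ell^C/R ,
\]
where we used $d\ge5$. If $b\ge1$, then $|\delta(w)|\le M^b+bM+k$. If $w$ meets only the box $\Lambda_{y_j}$, then $\delta(w)=0$ unless $w$ also meets some $S_i$ with $i\ne j,j+1$. The total $\nu$-measure of such trajectories is at most $k\ell^CR^{d-2}D^{3-d}$. Finally, by the strong Markov property, the trajectories meeting $b\ge2$ boxes have measure at most $CkR^{d-2}(Ck(R/D)^{d-2})^{b-1}$. Altogether $\int|\delta|\,d\nu\le N^{-1/10}$, so $|\frac d{ds}\IE_s[\Phi]|\le N^{-1/10}\,\IE_s[\Phi]$, as required.

\smallskip
{\it The last claim.} By the decoupling and (\ref{Fplus}), it suffices to bound $e^{t\cdot x}$ times the probability that $\cC$ contains $x$ and two sites with $h(z'-z)\ge D$ and $\tau_t(z'-z)\le\delta_N$. We may assume $t\cdot x\ge0$. By (\ref{H}) we also have $\tau_t(z-z')\le e^{-cD}$. We apply (\ref{Rc}) and (\ref{pair}) with $\lceil p\log N\rceil$ in place of $\ell$, and obtain the bound $N^{C-cp}+N^{Cp}(\delta_N+e^{-cD})$ for every $p\ge1$.
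\end{proof}

We now group the kernels four at a time. Write $T_s$ for the restriction of $T$ to $y\in\IH_s$. In products of kernels we convolve in $y$ and sum over the intermediate states, with the indicated weights. For $4D\le L\le16D$ put
\begin{gather*}
\mathbf T_L=T_D\,(\pi\phi)\,T_D\,(\pi\phi)\,T_D\,(\pi\phi)\,T_{L-3D},\\
\mathbf a(\eta)=\sum_{\eta'}(T_D\,\pi\,T_D)(\eta,\eta')\,\pi(\eta'),\qquad
\mathbf b_L(\eta')=\sum_\eta\pi(\eta)\,(T_D\,\pi\,T_{L-3D})(\eta,\eta'),\\
\mathbf R_L(\eta,\eta')=M^{-3}\,\mathbf a(\eta)*\mathbf b_L(\eta').
\end{gather*}
These are measures in $y$, whose total mass we denote by $\|\cdot\|$. Define $\mathbf T_L^\circ$ with $T^\circ$ in place of $T$, and let $\mathbf M_L=\max(\mathbf T_L^\circ,\mathbf R_L)$ pointwise.

\begin{proposition}\label{doeblin}
There is $\kappa=N^{o(1)}$, $\kappa\ge1$, such that for all $L,\eta,\eta'$,
\begin{equation}\label{doe}
\mathbf T_L^\circ\le\mathbf M_L\le\mathbf T_L,\qquad\mathbf R_L\le\mathbf M_L,\qquad\|\mathbf M_L(\eta,\eta')\|\le\kappa\,\|\mathbf R_L(\eta,\eta')\| .
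\end{equation}
\end{proposition}

\begin{proof}
Fix $y_0=0,y_1,\dots,y_4$, and work in the model $\mu_0$ of the last proof, with the states $\eta_0=\eta$ and $\eta_4=\eta'$ frozen. The decreasing functions $f_1f_2$ and $f_3f_4$ are positively correlated, and $\phi\ge1/M$. Hence $\mathbf R_L\le\mathbf T_L$. It remains to show that $\|\mathbf T^\circ_L(\eta,\eta')\|\le N^{o(1)}\|\mathbf a(\eta)\|\,\|\mathbf b_L(\eta')\|$.

Suppose that there are four strict links $S_1,\dots,S_4$, each vacant in its cloud. Put $a=t\cdot y_2$ and $\rho=\ell^{3/2}$. By (\ref{dir}), $t\cdot y_1\le a-cD$ and $t\cdot y_3\ge a+cD$. Follow a path in $S_2$ from $y_1$ to $y_2$ until its first site $z$ of level $\ge a-\rho$. Follow a path in $S_3$ from $y_2$ to $y_3$ starting at its last site $z'$ of level $\le a+\rho$. By (\ref{dir}), $z,z'\in B(y_2,C\rho)$ and $h(z)\le2D\le h(z')$. Hence three events occur:
\begin{itemize}
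\item[$E^-$:] $f_1=1$, and the second cloud avoids an $\ell$-thin directed path from $y_1$ to $z$ with levels $\le t\cdot z$ and heights $\ge D-r$;
\item[$E^+$:] the mirror event for $f_4$, the third cloud, and a path from $z'$ to $y_3$;
\item[$E^0$:] $y_2+\eta_2$ avoids an $\ell$-light crossing of $[a-\rho+2\ell^{3/4},a+\rho-2\ell^{3/4}]$ in $B(y_2,C\rho)$.
\end{itemize}
For the last one we use a crossing in $S_2\cup S_3$. The three events share only the Poisson process which generates $\eta_2$. We apply Lemma \ref{BK} to this process, conditionally on all the others, with (\ref{inter}). Since $B(y_2,C\rho)\subset\Lambda_{y_2}$, we may use (\ref{cross}) for $E^0$. We find
\[
\IP_0[E^-\cap E^0\cap E^+]\le e^{C\ell^{3/4}}e^{-2\rho}\,\IP_0[E^-]\,\IP_0[E^+].
\]

The second cloud consists of the trajectories generating $y_1+\eta_1$, of an independent copy of all trajectories avoiding $\Lambda_{y_1}$, and of an independent extra process of trajectories meeting both $\Lambda_{y_1}$ and $\Lambda_{y_2}$. The first two parts form a cloud of intensity $\nu$. The extra process has total intensity at most $1$. Let $\chi(y_1,z)\ge\IP_0[E^-]$ be the probability of $E^-$ without the extra process. It does not depend on $y_2$. We treat $E^+$ in the same way. Since $t\cdot(z'-z)\le2\rho$, and there are at most $\ell^C$ choices of $(y_2,z')$ given $z$, translation invariance yields
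\[
\|\mathbf T_L^\circ(\eta,\eta')\|\le N^{o(1)}X(\eta)\,X'(\eta'),\qquad
X(\eta)=\sum_{y_1\in\IH_D}\ \sum_{0\le2D-h(z)\le C\rho}e^{t\cdot z}\chi(y_1,z),
\]
where $X'$ is the mirror quantity.

Given $z$, let $i=2D-h(z)$. By (\ref{exp}) and (\ref{fkg}), $z$ and $z+x_i$ are connected within $B(z,C'\rho)$ with probability at least $\tau(x_i)/2$. The union of such a connection with the path in $E^-$ is a link from $y_1$ to $z+x_i$, because $\rho=o(\ell^2)$. By the Harris--FKG inequality, and since the extra process is empty with probability at least $1/e$, we have
\[
\IE_0[f_1f_2]\ge\frac1{2e}\,\chi(y_1,z)\,\tau(x_i)\quad\mbox{for }y_2=z+x_i .
\]
Now $\tau_t(x_i)\ge\ell^{-C}$ by Lemma \ref{poly}, and the map $z\mapsto z+x_i$ is at most $C\rho$ to one. Thus $X(\eta)\le\ell^C\|\mathbf a(\eta)\|$. In the same way $X'(\eta')\le\ell^C\|\mathbf b_L(\eta')\|$.
\end{proof}

\section{Denouement}

We now derive a local limit theorem for $\tau_t$, and deduce Theorem \ref{main} from it. We identify each $\IH_n$ with $\IZ^{d-1}$ by dropping a coordinate which appears in $h$. We write $p_n=\tau_t/Z_n$ on $\IH_n$, and $\wh p_n(\theta)$, $\theta\in[-\pi,\pi]^{d-1}$, for its characteristic function. The centered Gaussian density with covariance $Q$ is denoted by $\varphi_Q$.

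\begin{proposition}\label{llt}
There are $Z\in[c,C]$, a vector $v$ with $h(v)=1$ and $|v|\le C$, and a symmetric matrix $Q$ with $c\le Q\le C$, all continuous in $t$, such that uniformly in $x\in\IH_n$,
\[
n^{\frac{d-1}2}\,\tau_t(x)=Z\,\varphi_Q\Big(\frac{x-nv}{\sqrt n}\Big)+O(n^{-1/500}).
\]
\end{proposition}

We need a quantitative form of a classical perturbation argument.

\begin{lemma}\label{spec}
Let $(\xi_j)$ be a finite Markov chain, all of whose transition laws dominate $\kappa^{-1}$ times one probability. Let $S_k$ be the sum of the first $k$ increments of a Markov additive process over it, each of norm at most $w$. There is an analytic function $\lambda$ on the complex ball $|\zeta|\le1/(32\kappa w)$, real and convex for real $\zeta$, with $\lambda(0)=0$ and $|\lambda|\le1$, such that for any initial law and any function $W$ with stationary mean $\overline W$,
\[
E[W(\xi_k)e^{\zeta\cdot S_k}]=e^{k\lambda(\zeta)}\Big(\overline W+O\big(\kappa\,\|W\|_\infty\,(w|\zeta|+e^{-k/(4\kappa)})\big)\Big).
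\]
\end{lemma}

\begin{proof}
Let $P_\zeta f(\eta)=E_\eta[e^{\zeta\cdot S_1}f(\xi_1)]$, and let $\Pi$ be the stationary projection. In the supremum norm $\|P_0^j-\Pi\|\le2(1-1/\kappa)^j$. Hence $(z-P_0)^{-1}=\Pi/(z-1)+\sum_{j\ge0}z^{-j-1}(P_0^j-\Pi)$ has norm at most $8\kappa$ on the circles $|z-1|=1/(4\kappa)$ and $|z|=1-1/(2\kappa)$. Moreover $\|P_\zeta-P_0\|\le2w|\zeta|\le1/(16\kappa)$. So $P_\zeta$ has one simple eigenvalue $e^{\lambda(\zeta)}$ inside the first circle, and the rest of its spectrum lies inside the second. Cauchy's formula gives $P_\zeta^k=e^{k\lambda(\zeta)}\Pi_\zeta+O(\kappa(1-1/(2\kappa))^k)$, with $\|\Pi_\zeta-\Pi\|\le C\kappa w|\zeta|$. For real $\zeta$, $e^{\lambda(\zeta)}$ is the spectral radius of $P_\zeta$, so $\lambda$ is a limit of normalized logarithmic Laplace transforms and is convex.
\end{proof}

\noindent
{\it Proof of Proposition \ref{llt}.} Let $N_0=N^{99/100}$, $N_0\le n\le N$ and $4D\le L\le8D$. Write $n=kL+L'$ with $L\le L'<2L$, so that $k\ge cN^{1/100}$. We put
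\[
G_n=\sum_{\eta,\eta'}\pi(\eta)\,\big((\mathbf M_L\,\pi\phi)^k\,\mathbf M_{L'}\big)(\eta,\eta')\,\pi(\eta'),\qquad g_n=G_n/\|G_n\| .
\]
By (\ref{doe}), $G_n$ lies between two functions $G^\circ$ and $G$ of Proposition \ref{markov}, and so obeys (\ref{approx}). With Lemma \ref{poly} it follows that $g_n$ and $p_n$ are at total variation distance $O(N^{-1/40})$.

Except in the last position, only the states with $\|\mathbf a(\eta)\|>0$ contribute. On these states the matrix $\|\mathbf M_L(\eta,\eta')\|\,\pi\phi(\eta')$ lies between a non-zero rank one matrix, with columns proportional to $\|\mathbf a(\cdot)\|$, and $\kappa$ times that matrix. It therefore has a Perron eigenvalue $\mu_L>0$ and an eigenvector $\psi$ with $\|\mathbf a\|\le\psi\le\kappa\|\mathbf a\|$. Let $(\xi_j,Y_j)$ be the Markov additive process with transition probabilities
\[
\mathbf M_L(\eta,\eta';y)\,\pi\phi(\eta')\,\frac{\psi(\eta')}{\mu_L\,\psi(\eta)},
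\]
and initial law proportional to $\pi\psi$. We call a step {\it marked} if it uses the part $\mathbf R_L$ of $\mathbf M_L$. By (\ref{doe}), the marked part of every transition law of $\xi$ dominates $\kappa^{-1}$ times one fixed probability. Moreover
\begin{equation}\label{chain}
G_n(x)=C_{L,L'}\,\mu_L^k\,E[W(\xi_k);\ Y_1+\dots+Y_k+Y'=x],\qquad1\le W\le\kappa^2 .
\end{equation}
Here $W$ is proportional to $\psi^{-1}\sum_{\eta'}\|\mathbf M_{L'}(\cdot,\eta')\|\,\pi(\eta')$, the last increment $Y'\in\IH_{L'}$ is drawn given $\xi_k$, and neither $W$ nor the factor $C_{L,L'}$ depends on $k$. We take $L=4D$ in the first three steps.

\smallskip
{\it Step 1: concentration.} Let $(C_\beta)$ be the statement that $\tau_t(x)=O(n^{-\infty})$ uniformly over $x\in\IH_n$ with $|x-x_n|>n^\beta$. It holds for $\beta>1$ by (\ref{H}). Assume $(C_\beta)$ and put $w=(16D)^\beta$. By the last claim of Proposition \ref{markov} and Lemma \ref{poly}, the vectors $Y_j-x_L$ and $Y'-x_{L'}$ all have norm at most $w$, outside an event of negligible probability. Replace those of larger norm by $0$. We apply Lemma \ref{spec} with real $\zeta$ of norm $c/(\kappa w\sqrt k)$, together with Cauchy's estimates for $\lambda$ and the exponential Chebyshev inequality. We find that $g_n$ gives negligible mass to the complement of some ball of radius $\kappa w\sqrt k\log^2N$.

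By (\ref{approx}), $\tau_t$ is negligible outside this ball, which must then contain $x_n$. Taking $n=N$ we obtain $(C_{\beta'})$ for every $\beta'>\frac{49}{50}\beta+\frac1{100}$. Finitely many iterations give $(C_\beta)$ for any $\beta>\frac12$.

Let $\frac12<\beta<1$. Since $\tau_t(x_i+x_j)\ge(i+j+2)^{-C}$, we deduce that $x_{i+j}-x_i-x_j=O((i+j)^\beta)$. So $\lim_j2^{-j}x_{2^ji}$ exists, is within $O(i^\beta)$ of $x_i$, and is additive in $i$. Hence $x_i=i\bar v+O(i^\beta)$ for some $\bar v$. Fix a small $\ve>0$, depending only on $d$. From now on we center $Y_j$ at $L\bar v$ and $Y'$ at $L'\bar v$, and truncate at $w=L^{1/2}N^\ve$.

\smallskip
{\it Step 2: large frequencies.} Group the steps into pairs $(2i-1,2i)$. Given the past, both steps of a pair are marked with probability at least $\kappa^{-2}$. Condition on the states $\xi_{2i}$, on the set of doubly marked pairs, and on all other steps. The displacements of the doubly marked pairs are then independent. Each of their laws has as a convolution factor the probability $q$ proportional to $\sum_\eta\pi\phi(\eta)\,\mathbf b_L(\eta)*\mathbf a(\eta)$. Hence
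\[
|\wh g_n(\theta)|\le\kappa^2\exp\big\{-\lfloor k/2\rfloor\,\kappa^{-2}\,(1-|\wh q(\theta)|)\big\}.
\]
The measure defining $q$ lies between $G$ and $M^2G$, where $G$ is (\ref{G}) for the four gaps $D,L-3D,D,D$. By (\ref{approx}), $q\ge p_L/(4M^2)$ up to a measure of negligible mass. Therefore
\begin{equation}\label{four2}
|\wh g_n(\theta)|\le2\kappa^2\exp\big\{-k\,N^{-o(1)}\,(1-|\wh p_L(\theta)|)\big\}.
\end{equation}

Let $(S_\beta)$ be the statement that $1-|\wh p_n(\theta)|\ge c(\beta)\min(1,n^{2\beta}|\theta|^2)$ for large $n$. By (\ref{fkg}) the values of $p_n$ at neighboring points of $\IZ^{d-1}$ are comparable, which gives $(S_0)$. Assume $(S_\beta)$, and let $0<\beta'<\frac{49}{50}\beta+\frac1{100}$. By (\ref{four2}), $|\wh p_N(\theta)|\le\frac12$ for $|\theta|\ge N^{-\beta'}$. Every characteristic function satisfies $1-|\wh p(j\theta)|^2\le j^2(1-|\wh p(\theta)|^2)$ for integers $j\ge1$, and so $(S_{\beta'})$ follows. Thus $(S_\beta)$ holds for all $\beta<\frac12$. Returning to (\ref{four2}), we see that for $N_0\le n\le N$,
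\begin{equation}\label{high}
\wh g_n(\theta)=\ngl\quad\mbox{when }|\theta|\ge n^{-1/2}N^\ve .
\end{equation}

{\it Step 3: small frequencies.} For $|\theta|\le n^{-1/2}N^\ve$ we have $\kappa w|\theta|\le k^{-1/2}N^{3\ve}$. We apply Lemma \ref{spec} with $\zeta=i\theta$, and expand $k\lambda$ to second order. By Cauchy's estimates the remainder is $O(k^{-1/2}N^{9\ve})$. Dropping the centered increment $Y'$, and replacing $k$ by $n/L$, cause smaller errors. We obtain a vector $v_N$ and a matrix $0\le Q_N\le N^{3\ve}$, independent of $n\in[N_0,N]$, with
\begin{equation}\label{low}
\wh g_n(\theta)=\exp\big\{in\,\theta\cdot v_N-\tfrac n2\,\theta\cdot Q_N\theta\big\}+O(N^{-1/250})\quad\mbox{when }|\theta|\le n^{-1/2}N^\ve .
\end{equation}
Comparison with (\ref{high}) shows that $Q_N\ge N^{-2\ve}$.

The expansion (\ref{low}) also holds for $\wh p_n$, which does not depend on $N$. We compare the expansions of $\wh p_N$ given by the parameters $N$ and $2N$ on the ball $|\theta|\le N^{-1/2-2\ve}$. There both exponentials have modulus close to $1$, so by continuity in $\theta$ their exponents differ by $O(N^{-1/250})$. This gives
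\[
\sqrt N\,|v_N-v_{2N}|+\|Q_N-Q_{2N}\|\le CN^{-1/250+4\ve}.
\]
Along powers of $2$, $v_N$ and $Q_N$ therefore converge at these rates to limits $v$ and $Q$. Looking at one large $N$, for which $CN^{-1/250+4\ve}\le N^{-2\ve}/2$, we see that $c\le Q\le C$.

Given $n$, let $N$ be the power of $2$ with $N/2<n\le N$. Then (\ref{low}) holds with $v$ and $Q$, with error $O(N^{-1/250+6\ve})$. For small $\ve$, Fourier inversion and (\ref{high}) give
\begin{equation}\label{gllt}
n^{\frac{d-1}2}g_n(x)=\varphi_Q\big((x-nv)/\sqrt n\big)+O(n^{-1/500}).
\end{equation}
By (\ref{approx}) the same is true of $p_n$.

\smallskip
{\it Step 4: the total mass.} We now let $L$ vary. If $n,n'\in[N_0,N]$ are congruent modulo $L$, then (\ref{approx}), (\ref{chain}) and Lemma \ref{spec} with $\zeta=0$ yield
\[
\log Z_{n'}-\log Z_n=\frac{n'-n}L\log\mu_L+O(N^{-1/40}).
\]
We know that $|\log Z_n|\le C\log N$. Taking $n'-n$ of order $N$ we find $|\log\mu_L|\le CLN^{-1}\log N$. Hence $\log Z_{n'}-\log Z_n=O(N^{-1/200})$ for congruent $n,n'\in[N_0,8N_0]$. For arbitrary $n,n'\in[2N_0,8N_0]$, choose $L\in[4D,8D]$ with $n'-L\equiv n$ modulo $4D$. Passing through $n'-L$, we obtain the same bound. Summing over dyadic scales gives $Z_n=Z(1+O(n^{-1/200}))$ with $c\le Z\le C$. Together with (\ref{gllt}), this is the announced expansion.

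Finally $Z_n$, the mean of $p_n$ divided by $n$, and $|\wh p_n(\theta/\sqrt n)|$ are continuous in $t$. They converge uniformly in $t$ to $Z$, $v$ and $e^{-\theta\cdot Q\theta/2}$, which are therefore continuous. By (\ref{H}), $|v|\le C$. \hfill$\square$

\bigskip\noindent
{\it Proof of Theorem \ref{main}.} By Proposition \ref{llt}, $\tau_t$ decays only polynomially along the direction $v=v(t)$. With (\ref{tilt}) this gives $m(v)=t\cdot v$.

Conversely let $x\in\IR^d\setminus\{0\}$ satisfy $m(x)=t\cdot x$. We claim that $x$ is a positive multiple of $v(t)$. For $e\perp v(t)$ and small $\delta>0$, choose $\lambda_\delta>0$ so that $t_\delta=\lambda_\delta(t+\delta e)\in\partial\cW$. We have $t_\delta\cdot v(t_\delta)=m(v(t_\delta))\ge t\cdot v(t_\delta)$, and $e\cdot v(t_\delta)\to0$ by continuity. Hence $\lambda_\delta\ge1-o(\delta)$. The inequality $t_\delta\cdot x\le m(x)=t\cdot x$ now forces $e\cdot x\le0$. Since $e\perp v(t)$ is arbitrary and $t\cdot x>0$, the claim follows. In particular each supporting hyperplane touches the unit ball of $m$ at a single point, so that this ball is strictly convex.

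Given $x\in\IZ^d\setminus\{0\}$, choose $t\in\partial\cW$ with $t\cdot x=m(x)$. Then $x=nv$ with $n=h(x)=|x|/|v|$. Proposition \ref{llt} gives (\ref{OZ}), with
\[
\Psi=Z\,|v|^{\frac{d-1}2}\,\varphi_Q(0).
\]
More generally, $|x|^{(d-1)/2}\tau_t(x)$ tends to this value as $x\to\infty$ at bounded distance from the ray $\IR_+v$. In particular the value does not depend on the choice of $h$. If $t$ and $t'$ correspond to the same ray, then $e^{(t-t')\cdot x}$ has the same positive limit along all such sequences. Shifting a sequence by a coordinate vector shows that $t=t'$. Thus the convex function $m$ is differentiable, hence $C^1$, away from $0$, and $t=\nabla m(x)$. It follows that $\Psi$ is a continuous positive function of $x/|x|$. \hfill$\square$

\begin{remark}\rm ~

\noindent
1) When $d=4$, Theorem \ref{four} rules out (\ref{OZ}) in every open cone, but we have not determined the true prefactor, nor a pointwise version of the bound. A formal evaluation of (\ref{cov}) suggests a prefactor $|x|^{-3/2-\beta+o(1)}$, with $\beta$ proportional to $u\,(\partial_um(x/|x|))^2$. We have no proof of this.

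\noindent
2) The exponent $1/500$ has not been optimized. Our constants depend on $u$ through (\ref{exp}), and the proofs give no information on their behavior as $u$ decreases to $u_*$. \hfill$\square$
\end{remark}

\end{document}
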